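# Sums of squares of rational functions and the Griffiths–Harris conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Pythagoras number of $\mathbb R(x_1,\dots,x_n)$ is at least $\max\{n+3,\ 2n+2-2\lceil\log_2 n\rceil\}$ for $n\ge3$. The previous bound, $n+2$, dates from 1971. The three-variable case rests on a theorem about curves on double solids. The same argument proves the conjecture of Griffiths and Harris that, on a very general hypersurface of degree $d\ge6$ in $\mathbb P^4$, every curve has degree divisible by $d$ and the Abel–Jacobi map is zero. We also answer a question of Becher and Unger on involutions over pythagorean fields.

## 1. Introduction

By Pfister's local-global principle, a quadratic form over a real field $K$ whose signatures all vanish is torsion in the Witt ring. Becher and Unger [BU] study this principle for forms and involutions, including the size of the torsion order.

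For forms, the torsion order is governed by the *Pythagoras number* $p(K)$, the least $N$ such that every sum of squares in $K$ is a sum of $N$ squares. The exponent of the torsion subgroup of the Witt ring is the least power of $2$ that is at least $p(K)$ [Lam, Ch. XI, §5].

The basic open case is Pfister's problem of determining $p_n=p(\mathbb R(x_1,\dots,x_n))$. This is the quantitative form of Hilbert's 17th problem; see [Be] for a survey. To my knowledge, the best previous bounds are
$$n+2\le p_n\le 2^n\qquad(n\ge2).$$
The upper bound is due to Pfister [Pf]. The lower bound combines the equality $p_2=4$ of Cassels, Ellison and Pfister [CEP] with Cassels' inequality $p_{n+1}\ge p_n+1$ [Ca]. We improve the lower bound for every $n\ge 3$, and double it asymptotically.

**Theorem 1.** *For every real field $k$ and every $n\ge3$,*
$$p(k(x_1,\dots,x_n))\ \ge\ 2n+2-2\lceil\log_2n\rceil .$$

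Call a form *very general* if its coefficients are algebraically independent over $\mathbb Q$.

**Theorem 2.** *Let $e\ge5$ be odd, and let $f\in\mathbb R[x_0,\dots,x_3]$ be a very general positive definite form of degree $2e$. Then $f(1,x_1,x_2,x_3)$ is not a sum of five squares of rational functions. Hence $p_3\ge6$, and $p_n\ge n+3$ for all $n\ge3$.*

These results do not decide whether $p_n=2^n$.

Colliot-Thélène [CT1] derived $p_2=4$ from the Noether–Lefschetz theorem for double planes. For Theorem 2 we need an analogue for curves on threefolds.

**Theorem 3.** *Let $X$ be one of the following complex threefolds.*

1. *A very general hypersurface of degree $d\ge6$ in $\mathbb P^4$. Put $D=d$.*
2. *The double cover of $\mathbb P^3$ branched along a very general surface of degree $2e\ge10$. Put $D=2$.*

*Then every curve on $X$ has degree divisible by $D$, the degree being taken against the pullback of $\mathcal O(1)$. Moreover, the Abel–Jacobi map vanishes on homologically trivial $1$-cycles on $X$.*

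In the first case, both assertions were conjectured by Griffiths and Harris [GH]; see also [BW, §2.1]. The main earlier results are these:

- Kollár [Ko] proved nontrivial divisibility of curve degrees for certain $d$.
- Paulsen [Pa] proved the degree conjecture for a set of degrees of positive density, the smallest being $5005$.
- Green [Gr] and Voisin (see [Vo, Ch. 7]) proved that the Abel–Jacobi image is torsion. Müller-Stach [MS] extended their method to cyclic covers.

Our new step removes the torsion. The Green–Voisin argument attaches to a curve a flat rational cohomology class of weight at most $4$ on the complement of a curve. Such a class vanishes on a $3$-torus that collapses in a degeneration, because that torus detects only weight $6$. The monodromy translates of one such torus generate the integral homology of the affine part of $X$. It follows that the class is integral.

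Degeneration combined with monodromy has been used before to study torsion classes on Zariski open sets, by Bloch and Esnault [BE] and by Gabber [CT2, Appendix].

Finally, [BU] ends by asking whether an algebra with involution $\Psi$ of signature zero over a pythagorean field always has $2\times\Psi$ hyperbolic. The answer is no.

**Theorem 4.** *There is a real pythagorean field carrying a degree $4$ algebra with orthogonal involution $\Psi$ such that $\Psi$ has signature zero at every ordering and $2\times\Psi$ is anisotropic.*

## 2. Proof of Theorem 1

We use the Cassels–Pfister subform theorem [Lam, Ch. IX, §2]. It says that if $\varphi$ is an anisotropic form over $K$, $q$ is a regular form, and $\varphi$ represents $q(y_1,\dots,y_r)$ over $K(y_1,\dots,y_r)$, then $q$ is a subform of $\varphi$. We combine it with a valuation whose residue field is not real. Valuations are used to bound related invariants in [BL].

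Let $K=k(x_1,\dots,x_m)$. For $I\subseteq\{1,\dots,m\}$ put $a_I=\prod_{j\in I}(1+x_j^2)$. Choose a set $\mathcal I$ of $r$ distinct nonempty subsets, where $1\le r\le 2^m-1$.

**Proposition 5.** *The polynomial $f=\sum_{I\in\mathcal I}a_Iy_I^2$ is a sum of $2r$ squares, but not of $2r-1$ squares, in $K(y_I:I\in\mathcal I)$.*

*Proof.* Each $a_I$ is a sum of two squares, which gives the first claim.

Suppose $f$ is a sum of $2r-1$ squares. Since $K$ is real, the subform theorem embeds $q=\langle a_I\rangle_{I\in\mathcal I}$ in $(2r-1)\times\langle1\rangle$. So the $(r+1)$-dimensional form $q\perp\langle1\rangle$ embeds in $2r\times\langle1\rangle$. Over $K(i)$, where $i^2=-1$, the latter form has a totally isotropic subspace of dimension $r$. Hence $q\perp\langle1\rangle$ is isotropic over $K(i)$.

Give $K(i)$ the lexicographic $\mathbb Z^m$-valued valuation with parameters $x_1-i,\dots,x_m-i$. The value of $a_I$ is the indicator vector of $I$. These vectors, including the zero vector for $a_\emptyset=1$, are distinct modulo $2\mathbb Z^m$. The nonzero terms of a sum $c_\emptyset^2+\sum a_Ic_I^2$ therefore have distinct values and cannot cancel. This contradicts isotropy. ∎

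By homogeneity, setting one $y_I$ equal to $1$ does not reduce the number of squares needed. This leaves $m+r-1$ variables. Given $n\ge3$, take $m=\lceil\log_2n\rceil\ge2$ and $r=n+1-m\le2^m-1$. Theorem 1 follows. ∎

## 3. Proof of Theorem 3

We use standard mixed Hodge theory [De, PS]. Pullbacks, cup products and residue maps are morphisms of mixed Hodge structures, with the usual Tate twists. Such morphisms are strict for the weight filtration $W$ and the Hodge filtration $F$.

### 3.1. Set-up

We treat both cases together, writing $X=\{G=0\}$.

- **Case I.** Here $S=\mathbb C[x_0,\dots,x_3,w]$, $G\in S_d$ and $X\subset\mathbb P^4$. Put $a=d-5$.
- **Case II.** Here $S=\mathbb C[x_0,\dots,x_3]$, $d=2e$, $G=w^2-f$ with $f\in S_d$, and $X\subset\mathbb P(1,1,1,1,e)$. Put $a=e-4$.

In both cases $a\ge1$. Set
$$Y=X\cap\{x_0=0\},\qquad C=X\cap\{x_0=x_1=0\},\qquad X^\circ=X\setminus Y\subset\mathbb C^4 .$$
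Let $T$ be the space of all $G$ for which $X$, $Y$ and $C$ are smooth. It is Zariski open in an affine space with tangent space $S_d$. The triples $(X,Y,C)$ form a topologically locally trivial family over $T$.

In Case II, $X$ is the quotient of the smooth hypersurface $u^d=f$ in $\mathbb P^4$ by $\mu_e$, with $w=u^e$. So in both cases $H^4(X,\mathbb Q)$ is one-dimensional. The curve $C$ has degree $D$.

Fix a very general $X$ and an integral $1$-cycle $z$ on it. Put
$$Z=z-\frac{\deg z}{D}\,C,\qquad \Sigma=|z|\cup C,\qquad V=X\setminus\Sigma .$$
With any coefficient group, the cohomology of a smooth threefold with supports in a curve vanishes in degrees at most $3$. In degree $4$ it has one copy of the coefficient group for each component of the curve. Thus there is an exact sequence
$$0\to H^3(X,\mathbb Q)\to H^3(V,\mathbb Q)\xrightarrow{\ \mathrm{res}\ }\bigoplus_{\text{components of }\Sigma}\mathbb Q(-2)\to H^4(X,\mathbb Q).\tag{1}$$
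In particular, **$H^3(V,\mathbb Q)$ has weights at most $4$.** Since $\deg Z=0$, the cycle $Z$ lies in the image of $\mathrm{res}$.

We now put these data in a family. They are defined over a finitely generated extension of $\overline{\mathbb Q}$. They therefore spread out over a $\overline{\mathbb Q}$-variety, whose generic point gives the original data. This variety dominates $T$ because $X$ is very general. After shrinking it, we may assume that:

- it is smooth over $T$;
- the components of $\Sigma$ vary in families of distinct irreducible curves;
- the family is topologically locally trivial and has a simultaneous log resolution.

Take a slice through the complex point giving $(X,z)$. We obtain a connected variety $T'$, an étale map $T'\to T$, and a family $(X_s,z_s,\Sigma_s,V_s)_{s\in T'}$ containing the original data. Over $T'$, sequence (1) is an exact sequence of variations of mixed Hodge structure.

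Fix a dense Zariski open set $T^\circ\subset T$ over which $T'\to T$ is a finite covering.

### 3.2. A flat class

This step is the argument of Green and Voisin, in the form that we need.

**Lemma 6.** *The local system $H^3(V_s,\mathbb C)$ on $T'$ has a flat global section that lies in $F^2$ and has residue $Z$.*

*Proof.* Let $\mathcal H$ be the holomorphic bundle with fibres $H^3(X_s,\mathbb C)$. We claim that the sequence of analytic sheaves
$$0\to F^2\mathcal H\xrightarrow{\nabla}\Omega^1\otimes F^1\mathcal H\xrightarrow{\nabla}\Omega^2\otimes\mathcal H\tag{2}$$
is exact.

Let $J\subset S$ be the Jacobian ideal of $G$ in Case I and of $f$ in Case II, and put $R=S/J$. Griffiths' theorem [Vo, Ch. 6] gives
$$H^{3-q,q}(X)\cong R_{a+qd}.$$
It identifies the infinitesimal variation with multiplication by $S_d$, up to nonzero constants.

To obtain this in Case II, apply the theorem to $u^d=f$ and take $\mu_e$-invariants. The invariant residue forms have numerators $u^{e-1}A(x)$, where
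$$\deg A=(q+1)d-5-(e-1)=a+qd.$$
In both cases $R_{a+qd}=0$ for $q\ge4$.

Filter the de Rham complex in (2) by the subcomplexes $\Omega^\bullet\otimes F^{p-\bullet}\mathcal H$ for $p\ge2$. It suffices to prove that the graded complexes are fibrewise exact in degrees $0$ and $1$. By duality, this amounts to exactness of
$$\Lambda^2S_d\otimes R_k\to S_d\otimes R_{k+d}\to R_{k+2d}\to0,\qquad k=a+(p-2)d\ge1.\tag{3}$$

First replace $R$ by $S$ in (3). Surjectivity is clear. The kernel of multiplication is spanned by the elements
$$v\otimes (N/v)-v'\otimes(N/v'),$$
where $N$ is a monomial of degree $2d+k$ and $v,v'$ are monomial divisors of $N$ of degree $d$. Such an element comes from $\Lambda^2S_d\otimes S_k$ whenever $vv'$ divides $N$.

It is therefore enough to connect any two $d$-element subsets of a $(2d+k)$-element set by a chain in which consecutive subsets are disjoint. Since $k\ge1$, two subsets that differ by exchanging one element are both disjoint from a third. So such chains exist.

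Exactness passes from $S$ to $R$, because $J$ is generated in degree $d-1$ and hence $J_{k+2d}=S_dJ_{k+d}$. This proves the claim.

By strictness, $Z$ has local holomorphic lifts $\eta$ to $F^2H^3(V_s,\mathbb C)$. By Griffiths transversality, $\nabla\eta$ is a closed section of $\Omega^1\otimes F^1\mathcal H$. By (2), a unique correction by a section of $F^2\mathcal H$ makes $\eta$ flat. The flat local lifts are unique, so they glue. ∎

### 3.3. A torus whose orbit generates the homology

Choose $g\in S_d$ with all coefficients real and positive, and put
$$G_t=\begin{cases}x_0^{d-4}x_1x_2x_3w-tg&\text{in Case I},\\ w^2-x_0^{d-6}x_1^2x_2^2x_3^2+tg&\text{in Case II}.\end{cases}$$
Such $g$ are Zariski dense in $S_d$. We may therefore assume that $G_t\in T^\circ$ for all but finitely many $t$.

Work in the chart $x_0=1$, and write $x=(x_1,x_2,x_3)$. For $x\in(\mathbb C^*)^3$, the equation $G_0=0$ has the simple root $w=0$ in Case I and the simple root $w=x_1x_2x_3$ in Case II. This root extends to a holomorphic solution $w(t,x)$ of $G_t=0$ near $\{0\}\times(\mathbb C^*)^3$.

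For $r\in\mathbb R_{>0}^3$ and small $|t|$, define
$$\mathbb T_r=\{x:|x_j|=r_j\text{ for all }j\},\qquad \Theta_{t,r}=\{(x,w(t,x)):x\in\mathbb T_r\}\subset X_t^\circ .$$
Write $\Theta_t$ when $r=(1,1,1)$. For fixed $r$ and sufficiently small $|t|$, varying the radii shows that $\Theta_{t,r}$ is homologous to $\Theta_t$ in $X^\circ_t$.

Fix $\varepsilon>0$ so small that for $0<t\le\varepsilon$ we have $G_t\in T^\circ$, the torus $\Theta_t$ is defined, and $w(t,1,1,1)$ is real and positive. Put $b=G_\varepsilon$ and $\Theta=\Theta_\varepsilon$.

**Lemma 7.** *The $\pi_1(T,b)$-orbit of $[\Theta]$ generates $H_3(X_b^\circ,\mathbb Z)$. Also, $H_1(Y_b\setminus C_b,\mathbb Z)=0$.*

*Proof.* We first find a $3$-cycle that meets $\Theta$ once. Let $\Gamma$ be the set of real points of $X_b^\circ$ with $x_1,x_2,x_3>0$, and in Case I also $w>0$.

The set $\Gamma$ is compact:

- In Case I, the function $x_0^{d-4}x_1x_2x_3w/g$ is continuous on the nonnegative simplex in $\mathbb P^4(\mathbb R)$. It vanishes on the boundary, and $\Gamma$ is its level set for the value $\varepsilon$.
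- In Case II, the function $x_0^{d-6}x_1^2x_2^2x_3^2/g$ likewise vanishes on the boundary of the nonnegative simplex in $\mathbb P^3(\mathbb R)$. The set $\Gamma$ is the real locus over the compact region where this function is at least $\varepsilon$.

As an open subset of a regular level set in $\mathbb R^4$, $\Gamma$ is an orientable $3$-manifold. It meets $\Theta$ in exactly one point, the one over $x=(1,1,1)$. The $x_j$ are local coordinates there, and the two tangent spaces are $\mathbb R^3$ and $i\mathbb R^3$. Hence
$$\Theta\cdot\Gamma=\pm1.\tag{4}$$

We next use three classical facts about an isolated hypersurface singularity [AGV, Chs. 2–3]:

- The middle integral homology of its Milnor fibre is generated by the vanishing cycles of a Morsification.
- Its monodromy group is generated by the maps $\alpha\mapsto\alpha\pm(\alpha\cdot\delta)\delta$, where $\delta$ is a vanishing cycle.
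- This group acts transitively on the vanishing cycles, up to sign.

Apply these to the weighted homogeneous singularity $P=x_1^d+x_2^d+x_3^d+w^D$. Morsify it by a small general linear form $\ell$. In Case II we take $\ell$ independent of $w$.

For small noncritical $c$, the equation $P+x_0^{d-1}\ell-cx_0^d$ belongs to $T$. Its affine hypersurface is transverse to the weighted unit sphere and, by rescaling, to all larger weighted spheres. It therefore retracts onto the Milnor fibre. Since $T$ is connected, parallel transport identifies $H_3(X_b^\circ,\mathbb Z)$ with the Milnor lattice. Under this identification, the image of $\pi_1(T,b)$ contains the monodromy group of the singularity.

Let $\Lambda$ be the subgroup generated by the orbit of $[\Theta]$. It contains $(\Theta\cdot\delta)\delta$ for every vanishing cycle $\delta$. By transitivity, it contains $(\Theta\cdot\delta)\delta'$ for all vanishing cycles $\delta,\delta'$. Write $[\Gamma]$ as an integral combination of vanishing cycles. Then (4) gives $\delta'\in\Lambda$ for every $\delta'$, which proves the first assertion.

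For the same members of $T$, the surface $Y\setminus C$ is $\{x_2^d+x_3^d+w^D=-1\}$. This is the Milnor fibre of an isolated singularity in three variables, so it is simply connected [Mi]. ∎

### 3.4. Flat classes are integral

**Proposition 8.** *Let $\eta$ be a flat global section of $H^3(V_s,\mathbb Q)$ on $T'$. Suppose its residues along the components of $\Sigma_s$ other than $C_s$ are integers. Then each $\eta_s$ comes from $H^3(V_s,\mathbb Z)$.*

*Proof.* The reduction of $\eta_s$ modulo $\mathbb Z$ has zero residue away from $C_s$. It therefore extends uniquely to a class
$$\lambda_s\in H^3(X_s\setminus C_s,\mathbb Q/\mathbb Z).$$
These classes form a flat section on $T'$. We must show that $\lambda=0$.

The main point is the following claim:
$$\langle\lambda_s,\Theta\rangle=0\quad\text{for every }s\in T'\text{ above }b.\tag{5}$$

*Step 1: restriction to a curve.* Fix such a point $s$. Pull back the finite covering of $T^\circ$ along $t\mapsto G_t$, and let $B^\circ$ be the connected component containing $s$. Lift the interval $0<t\le\varepsilon$ to a path $s(t)$ in $B^\circ$ with $s(\varepsilon)=s$. As $t\to0$, this path tends to a point $o$ of the smooth completion of $B^\circ$.

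The value $\langle\lambda_{s(t)},\Theta_t\rangle$ is independent of $t$, so it suffices to compute it near $o$. After deleting finitely many points of $B^\circ$, we may choose a regular function $\tau$ on $B=B^\circ\cup\{o\}$ that has a simple zero at $o$ and no other zero.

*Step 2: a lift of weight at most $4$.* Let $\mathcal V\to B^\circ$ be the family of the varieties $V_\beta$. The curve $B^\circ$ has the homotopy type of a graph. By the Leray spectral sequence, restriction
$$H^3(\mathcal V,\mathbb Q)\to H^3(V_\beta,\mathbb Q)$$
maps onto the monodromy invariants, and these contain $\eta_\beta$. By (1), the target has weights at most $4$. Strictness gives a class
$$\tilde\eta\in W_4H^3(\mathcal V,\mathbb Q)$$
that restricts to $\eta_\beta$ on one fibre. By flatness, it does so on every fibre.

*Step 3: specialization.* Consider the variety
$$\{(\beta,x,w)\in B\times(\mathbb C^*)^3\times\mathbb C:\ G_{t(\beta)}(1,x,w)=0,\ \ \partial_wG_{t(\beta)}(1,x,w)\ne0\}.$$
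It is étale over $B\times(\mathbb C^*)^3$. Remove from it the closure of the surface swept out by the curves $\Sigma_\beta$. In Case II, also remove the component $w=-x_1x_2x_3$ of the fibre over $o$. Call the result $M$.

The variety $M$ is smooth. Its smooth divisor $U=\{\tau=0\}$ is identified with a dense open subset of $(\mathbb C^*)^3$, and $M\setminus U\subset\mathcal V$.

Let $\theta\in H^1(M\setminus U,\mathbb Q)$ be the class of $d\tau/(2\pi i\tau)$. It has weight at most $2$. The residue along $U$ lowers weights by $2$, so
$$\eta_o:=\operatorname{Res}_U(\tilde\eta\cup\theta)\in W_4H^3(U,\mathbb Q).$$

*Step 4: a torus in $U$.* Choose a nonzero polynomial $Q$ such that $U$ contains $(\mathbb C^*)^3\setminus\{Q=0\}$. Make the invertible monomial substitution
$$x_1=y_1,\qquad x_2=y_1^Ny_2,\qquad x_3=y_1^{N^2}y_2^Ny_3 .$$
For large $N$, the polynomial $Q$ becomes a monomial times a polynomial that does not vanish at $y=0$. So $U$ contains a Zariski open set which, near $y=0$, is the complement of the coordinate hyperplanes.

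A small torus $|y_1|=|y_2|=|y_3|=\rho$ thus lies in $U$, and it equals $\mathbb T_r$ for some $r$. Evaluation on this torus is the triple residue at $y=0$. This is a morphism of mixed Hodge structures $H^3(U,\mathbb Q)\to\mathbb Q(-3)$. Its target is pure of weight $6$, so it kills $W_4$. Therefore
$$\langle\eta_o,\mathbb T_r\rangle=0 .$$

*Step 5: return to the nearby fibre.* For a small closed disc $\Delta$ around $o$, the tori $\Theta_{t(\beta),r}$ give an embedding $\Delta\times\mathbb T_r\to M$ over $\Delta$. The residue map is adjoint to taking tubes. Hence, for $\beta\in\partial\Delta$, the Künneth formula gives
$$0=\langle\eta_o,\mathbb T_r\rangle=\pm\langle\tilde\eta\cup\theta,\ \partial\Delta\times\mathbb T_r\rangle=\pm\langle\eta_\beta,\Theta_{t(\beta),r}\rangle .$$
Take $\Delta$ sufficiently small and $\beta=s(t)$, and reduce modulo $\mathbb Z$. Since $\Theta_{t,r}$ is homologous to $\Theta_t$ in $X_t^\circ$, we get $\langle\lambda_{s(t)},\Theta_t\rangle=0$. This proves (5).

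*Step 6: monodromy.* Fix $s$ above $b$. Every $\gamma\in\pi_1(T,b)$ is represented by a loop in $T^\circ$. Lift this loop to a path from $s$ to some $s'$ above $b$. Flatness and (5) give
$$\langle\lambda_s,\gamma^{-1}\Theta\rangle=\langle\lambda_{s'},\Theta\rangle=0 .$$
By Lemma 7, $\lambda_s$ restricts to zero in
$$H^3(X_b^\circ,\mathbb Q/\mathbb Z)=\operatorname{Hom}(H_3(X_b^\circ,\mathbb Z),\mathbb Q/\mathbb Z).$$
Now consider the Gysin sequence
$$H^1(Y_b\setminus C_b,\mathbb Q/\mathbb Z)\to H^3(X_b\setminus C_b,\mathbb Q/\mathbb Z)\to H^3(X_b^\circ,\mathbb Q/\mathbb Z).$$
Its first group vanishes, again by Lemma 7. So $\lambda_s=0$. As $T'$ is connected, $\lambda=0$ everywhere. ∎

### 3.5. End of the proof

The flat complex sections of $H^3(V_s)$ are spanned by the flat rational ones, and $\operatorname{res}\eta=Z$ is a linear equation over $\mathbb Q$. Lemma 6 therefore gives a flat rational section $\eta$ with residue $Z$.

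By Proposition 8, $\eta$ is integral. In particular its residue along $C$ is an integer. By the definition of $Z$, this means that **$D$ divides $\deg z$.**

For the Abel–Jacobi statement, consider the flat rational sections with residue zero. By Proposition 8 they form a $\mathbb Q$-vector space contained in a lattice, so they all vanish. Hence $\eta$ equals the section from Lemma 6, and it lies in $F^2$.

Suppose $z$ is homologically trivial, so that $Z=z$. Its Abel–Jacobi invariant is, up to sign, the class of $\eta_{\mathbb Z}-\eta_F$ in
$$H^3(X,\mathbb C)\big/\big(F^2+H^3(X,\mathbb Z)\big).$$
Here $\eta_{\mathbb Z}\in H^3(V,\mathbb Z)$ and $\eta_F\in F^2H^3(V,\mathbb C)$ are any classes with residue $z$ [Ja, §9]. We may take both to be $\eta$, so the invariant is zero. Theorem 3 is proved. ∎

## 4. Proof of Theorem 2

**Proposition 9.** *Let $f\in\mathbb R[x_0,\dots,x_3]$ be positive definite of degree $2e$, with $e$ odd. If $f(1,x_1,x_2,x_3)$ is a sum of five squares in $\mathbb R(x_1,x_2,x_3)$, then the complex double solid $X:w^2=f$ contains a curve of odd degree.*

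*Proof.* Write $fg^2=p_1^2+\dots+p_5^2$ with real forms $g\neq0$ and $p_j$, where $\deg p_j=e+\deg g$. Resolve the rational map $(p_1:\dots:p_5)$ over $\mathbb R$. This gives a smooth projective real threefold $P$, a birational morphism $\nu:P\to\mathbb P^3$, and a morphism $\phi:P\to\mathbb P^4$.

Put $h=\nu^*\mathcal O(1)$ and $L=\phi^*\mathcal O(1)$. Let $q_1,\dots,q_5$ be the sections of $L$ that define $\phi$. There is a rational section $u$ of $L\otimes h^{-e}$ with $q_j=up_j/g$ for all $j$. Then
$$q_1^2+\dots+q_5^2=u^2f.\tag{6}$$

*The intersection number $L^2h$ is odd.* Neither $\sum q_j^2$ nor $f$ vanishes at a real point of $P$. By (6), the support of $E=\operatorname{div}(u)$ has no real points. Since $L=eh+E$ as divisor classes,
$$L^2h-e^2=E\cdot(L+eh)\cdot h .$$
The right side is the degree of a zero-cycle over $\mathbb R$ supported on $E$. All closed points of that support have degree $2$, so the right side is even. As $e$ is odd, so is $L^2h$.

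*The class $L^2$ is represented by curves that lift to $X$.* Now work over $\mathbb C$. On the plane
$$\Pi=\{y_1+iy_2=y_3+iy_4=0\}\subset\mathbb P^4$$
the form $\sum y_j^2$ is the square of a linear form. The same holds on each translate $\gamma\Pi$ with $\gamma\in\mathrm{SO}_5(\mathbb C)$.

The group $\mathrm{SO}_5(\mathbb C)$ has two orbits on $\mathbb P^4$, the quadric $\sum y_j^2=0$ and its complement. The plane $\Pi$ meets each orbit in codimension $2$. Kleiman's transversality theorem [Kl], applied on each orbit, shows that for general $\gamma$,
$$\dim\phi^{-1}(\gamma\Pi)\le1,\qquad \dim\big(\phi^{-1}(\gamma\Pi)\cap|E|\big)\le0 .$$
So $\phi^{-1}(\gamma\Pi)$ is a curve of class $L^2$ with no component in $|E|$. Some irreducible component $A$ has $h\cdot A$ odd.

On $A$, equation (6) reads $c^2=u^2f$, where $c$ is a section of $L$ and $u$ is generically invertible. Setting $w=c/u$ lifts the map from the normalization of $A$ to $\mathbb P^3$ to a morphism into $X$. The image is a curve whose degree divides $h\cdot A$, and is therefore odd. ∎

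For very general $f$ and $e\ge5$, Theorem 3 excludes curves of odd degree on $X$. This proves the first assertion of Theorem 2.

Very general positive definite forms exist, because the positive definite forms make up a nonempty open set. By Artin's theorem they are sums of squares of rational functions. Hence $p_3\ge6$, and Cassels' inequality gives $p_n\ge n+3$ for all $n\ge 3$. ∎

## 5. Proof of Theorem 4

For $\Psi=(A,\sigma)$, the multiple $n\times\Psi$ is the matrix algebra $M_n(A)$ with the involution $(a_{jk})\mapsto(\sigma(a_{kj}))$.

Let $k$ be the pythagorean closure of $\mathbb R(t)$. Every ordering of $\mathbb R(t)$ extends to $k$. Put $a=t$ and $b=-1-t$.

At orderings with $t>0$, $-1<t<0$ and $t<-1$, the pair $(a,b)$ has signs $(+,-)$, $(-,-)$ and $(-,+)$ respectively. So none of $-1,\pm a,\pm b,\pm ab$ is a square in $k$. Thus $E=k(\sqrt a,\sqrt b)$ has degree $4$ over $k$ and does not contain $\sqrt{-1}$. However, $-1=a+b$ is a sum of two squares in $E$.

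The field $K=k((x))((y))$ is real and pythagorean. Let
$$A=(x,a)_K\otimes_K(y,b)_K,$$
with standard generators satisfying $i_1^2=x$, $j_1^2=a$, $i_2^2=y$ and $j_2^2=b$. Define $\sigma(i_\nu)=-i_\nu$ and $\sigma(j_\nu)=j_\nu$. This is a tensor product of two orthogonal involutions, so $\Psi=(A,\sigma)$ is orthogonal of degree $4$.

Identify $E$ with $k(j_1,j_2)$, on which $\sigma$ is the identity. Then $A$ is the twisted iterated Laurent series ring $E((i_1))((i_2))$.

The Pfister form $4\times\langle1\rangle$ is isotropic over $E$, hence hyperbolic. So $M_4(E)$ contains an idempotent $\pi$ with $\pi^{\mathsf t}=1-\pi$. Viewed in $M_4(A)$, this idempotent shows that $4\times\Psi$ is hyperbolic. Hence all signatures of $\Psi$ vanish.

If $2\times\Psi$ were isotropic, there would be $u,v\in A$, not both zero, with
$$\sigma(u)u+\sigma(v)v=0.$$
Write the leading term of a nonzero element $u$ as $c\mu$, with $c\in E^\times$ and $\mu=i_1^\alpha i_2^\beta$. Then $\sigma(u)u$ has leading term $\sigma(\mu)c^2\mu$. Cancellation forces $u$ and $v$ to be nonzero with the same leading monomial. Their leading coefficients then satisfy $c^2+c'^2=0$, which is impossible in $E$. ∎

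## References

- [AGV] V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko, *Singularities of Differentiable Maps II*, Birkhäuser, 1988.
- [BL] K. J. Becher, D. B. Leep, Real fields, valuations, and quadratic forms, *Manuscripta Math.* 141 (2013).
- [BU] K. J. Becher, T. Unger, Weakly hyperbolic involutions, arXiv:1207.4658.
- [Be] O. Benoist, Writing positive polynomials as sums of (few) squares, *EMS Newsletter*, September 2017.
- [BW] O. Benoist, O. Wittenberg, On the integral Hodge conjecture for real varieties, I, arXiv:1801.00872.
- [BE] S. Bloch, H. Esnault, The coniveau filtration and non-divisibility for algebraic cycles, *Math. Ann.* 304 (1996).
- [Ca] J. W. S. Cassels, On the representation of rational functions as sums of squares, *Acta Arith.* 9 (1964).
- [CEP] J. W. S. Cassels, W. J. Ellison, A. Pfister, On sums of squares and on elliptic curves over function fields, *J. Number Theory* 3 (1971).
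- [CT1] J.-L. Colliot-Thélène, The Noether–Lefschetz theorem and sums of 4 squares in the rational function field $\mathbb R(x,y)$, *Compositio Math.* 86 (1993).
- [CT2] J.-L. Colliot-Thélène, Exposant et indice d'algèbres simples centrales non ramifiées, with an appendix by O. Gabber, *Enseign. Math.* 48 (2002).
- [De] P. Deligne, Théorie de Hodge II, *Publ. Math. IHÉS* 40 (1971).
- [Gr] M. Green, Griffiths' infinitesimal invariant and the Abel–Jacobi map, *J. Differential Geom.* 29 (1989).
- [GH] P. Griffiths, J. Harris, On the Noether–Lefschetz theorem and some remarks on codimension-two cycles, *Math. Ann.* 271 (1985).
- [Ja] U. Jannsen, *Mixed Motives and Algebraic K-Theory*, Lecture Notes in Math. 1400, 1990.
- [Kl] S. Kleiman, The transversality of a general translate, *Compositio Math.* 28 (1974).
- [Ko] J. Kollár, in: Trento examples, *Classification of Irregular Varieties*, Lecture Notes in Math. 1515, 1992.
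- [Lam] T. Y. Lam, *Introduction to Quadratic Forms over Fields*, AMS, 2005.
- [Mi] J. Milnor, *Singular Points of Complex Hypersurfaces*, Princeton, 1968.
- [MS] S. Müller-Stach, Syzygies and the Abel–Jacobi map for cyclic coverings, *Manuscripta Math.* 82 (1994).
- [Pa] M. Paulsen, On the degree of algebraic cycles on hypersurfaces, *J. Reine Angew. Math.* 790 (2022).
- [PS] C. Peters, J. Steenbrink, *Mixed Hodge Structures*, Springer, 2008.
- [Pf] A. Pfister, Zur Darstellung definiter Funktionen als Summe von Quadraten, *Invent. Math.* 4 (1967).
- [Vo] C. Voisin, *Hodge Theory and Complex Algebraic Geometry II*, Cambridge, 2003.
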